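# A two-sided Szegő theorem for compact subsets of the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alpan proved that, on any non-polar compact set $K\subset\mathbb C$, the squared $L^2$ Widom factors of a measure are at least its Szegő integral. We sharpen this bound on average by the Parreau–Widom and Blaschke sums of $K$, and we prove a corresponding upper bound. The exponents in both bounds are optimal, and no smoothness is assumed. We also show that a regular planar compact set has bounded Chebyshev Widom factors if and only if it is a Parreau–Widom set, and that one absolute constant bounds these factors for all continua. On every rectifiable Jordan region, Alpan's inequality is an asymptotic equality.

## 1. Introduction

Let $K\subset\mathbb C$ be compact and non-polar, with equilibrium measure $\mu_K$, and put
$$g(z)=\int\log|z-y|\,d\mu_K(y)-\log\operatorname{Cap}(K)\ge0 .$$
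Let $\Omega$ be the component of $\overline{\mathbb C}\setminus\operatorname{supp}\mu_K$ containing $\infty$. Put $E=\overline{\mathbb C}\setminus\Omega$ and $X=K\cap\Omega$. Then $g$ is the Green function of $\Omega$, and $X$ is polar. Define
$$P=\begin{cases}\sum_c g(c)&\text{if } g\equiv0\text{ on }E,\\ \infty&\text{otherwise,}\end{cases}\qquad\qquad B=\sum_{x\in X}g(x),$$
where $c$ runs over the critical points of $g$ in $\Omega\cap\mathbb C$, with multiplicity. If $K$ is regular, then $B=0$ and $P$ is the usual Parreau–Widom sum.

For a finite positive measure $d\mu=h\,d\mu_K+d\mu_s$ on $K$, with $\mu_s\perp\mu_K$, and a weight $w:K\to[0,\infty)$, the *Widom factors* are
$$W_n(\mu)=\frac{\inf_Q\|Q\|_{L^2(\mu)}}{\operatorname{Cap}(K)^n},\qquad M_n(K,w)=\frac{\inf_Q\sup_K|wQ|}{\operatorname{Cap}(K)^n}.$$
The infima are over monic polynomials of degree $n$. We write $M_n(K)=M_n(K,1)$, $S(w)=\exp\int\log w\,d\mu_K$ and $S(\mu)=S(h)$.

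### Previous results

The main theorem of Alpan [1] is
$$W_n(\mu)^2\ge S(\mu)\qquad\text{for all }n.\tag{1.1}$$
Under the hypotheses of [1] one may take $K=\operatorname{supp}\mu$. Alpan and Zinchenko [2] extended (1.1) to $L^p$ and showed that it is sharp.

*On the real line* much more is known. Christiansen [8] proved Szegő's theorem on Parreau–Widom sets. Christiansen, Simon and Zinchenko [10] proved $M_n(K)\le2e^P$ for regular sets, and Dukes and Zinchenko [12] allowed isolated points. For a regular real set together with isolated points, Alpan and Zinchenko [3] proved a "four-way" Szegő theorem. For $p=2$ their estimates are
$$\liminf W_n^2\ge S(\mu)e^{2B},\qquad \tfrac4\pi S(\mu)e^{P}\le\limsup W_n^2\le4S(\mu)e^{2P+2B}.$$

*In the plane* the best results were the following.

* Widom [16] treated finite unions of $C^{2+}$ curves and arcs.
* Andrievskii [4] proved that $M_n(K)$ is bounded for finite disjoint unions of quasidisks and quasiconformal arcs; see also [5]. For finite unions of general continua he proved $M_n(K)=O(\log n)$. Whether these factors are bounded is an open problem in [11, §3].
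* Bounded Widom factors were known to imply $P<\infty$ under a density hypothesis on characters [9], [1]. In general, both implications between $P<\infty$ and $\sup_n M_n(K)<\infty$ are recorded as open in [6].
* The limit $W_n(\mu)^2\to S(\mu)$ is known for $C^{1+}$ Jordan regions [7]. The limit $M_n(K)\to1$ is known for piecewise Dini-smooth Jordan curves [14].

### New results

Throughout, $C$ denotes absolute constants.

**Theorem A.** *Let $K\subset\mathbb C$ be any non-polar compact set, and let $\mu$ be a finite positive measure on $K$.*

*(a) If $\operatorname{supp}\mu=K$ and $S(\mu)>0$, then*
$$\liminf_{N\to\infty}\Big(\prod_{n=0}^{N-1}W_n(\mu)^2\Big)^{1/N}\ge S(\mu)\,e^{P+2B}.$$
*The right side may be infinite.*

*(b) If $P+B<\infty$, then*
$$\limsup_{n\to\infty}W_n(\mu)^2\le C\,S(\mu)\,e^{2P+2B}.$$

The four-way theorem for all planar supports follows at once.

**Corollary.** *If $\operatorname{supp}\mu=K$, then any three of the conditions $P<\infty$, $B<\infty$, $S(\mu)>0$ and $0<\limsup W_n(\mu)<\infty$ imply the fourth.*

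**Theorem B.** *Let $K\subset\mathbb C$ be any non-polar compact set.*

*(a) $M_n(K)\le Ce^{C(P+B)}$ for every $n$. In particular, $M_n(K)\le C$ for every nondegenerate continuum.*

*(b) If $P+B<\infty$ and $w$ is upper semicontinuous, then $\limsup M_n(K,w)\le C\,S(w)\,e^{P+B}$.*

*(c) $\limsup M_n(K)\ge e^{P/2+B}$.*

*Hence $\sup_nM_n(K)<\infty$ if and only if $P+B<\infty$.*

**Theorem C.** *Let $K$ be a closed Jordan region with rectifiable boundary. For every finite positive measure $\mu$ on $K$ and every upper semicontinuous weight $w$,*
$$\lim_{n\to\infty}W_n(\mu)^2=S(\mu),\qquad\lim_{n\to\infty}M_n(K,w)=S(w).$$

**Sharpness of Theorem A.** Let $K=\{|z^2-a|=1\}$ with $a>1$, and let $\mu=\mu_K$. Then $e^{2P}=a$. By symmetry, the extremal polynomials have the form $q(z^2-a)$ or $zq(z^2-a)$. Szegő's theorem on the circle gives $W_{2n}^2=1$ and $W_{2n+1}^2\to a$. So equality holds in (a), and $\limsup W_n^2=e^{2P}$.

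Next let $\mu=\mu_{\mathbb T}+\delta_x$ with $|x|>1$. Polynomials vanishing at $x$ give $\limsup W_n^2\le|x|^2=e^{2B}$. So equality again holds in (a), and $\limsup W_n^2=e^{2B}$.

Since $a$ and $|x|$ can be arbitrarily large, none of the four coefficients in the exponents can be improved. We do not optimize the constants $C$. For real sets, the explicit constants quoted above remain better.

**Method.** Andrievskii's estimates involve integrals of powers of $\operatorname{dist}(\zeta,K)/|\zeta-z|$ over a level curve of $g$ at height about $1/n$. We use duality and Jensen's formula, so that only the *geometric* mean of a similar expression is needed. A maximal function controls this mean without logarithmic loss. The lower bound comes from averaging Gram determinants over equally spaced configurations. Standard potential theory is used as in [15].

## 2. Level sets

By scaling, we assume from now on that $\operatorname{Cap}(K)=1$. In this section we also assume $g\equiv0$ on $E$, so that $g$ is continuous on $\mathbb C$.

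For $t>0$ put $E_t=\{g\le t\}$ and $g_t=(g-t)^+$, and let $\omega_t$ be the equilibrium measure of $E_t$. Then
$$\int\log|z-y|\,d\omega_t(y)=t+g_t(z).\tag{2.1}$$
Hence $\omega_t\to\mu_K$ weakly as $t\to0$. Also $\int H\,d\omega_t=H(\infty)$ for every $H$ harmonic in $\Omega$.

Suppose $t$ is not a critical value of $g$. Then $E_t$ is a disjoint union of analytic Jordan regions, and $d\omega_t=\frac1{2\pi}|\nabla g|\,ds$ on $\partial E_t$. By the argument principle for $\partial g$, the number of regions is $1+\#\{c:g(c)>t\}$.

Let $F$ be meromorphic in $\Omega$, with $F(z)=az^{-k}+\cdots$ at $\infty$ and $a\ne0$. Jensen's formula reads
$$\int\log|F|\,d\omega_t=\log|a|-kt+\sum_{y\in\Omega\cap\mathbb C}\operatorname{ord}_y(F)\,g_t(y),\tag{2.2}$$
where poles have negative order. For $F=2\partial g=1/z+\cdots$ it gives
$$\int\log|\nabla g|\,d\omega_t=-t+\sum_cg_t(c)\le P.\tag{2.3}$$

For real $N\ge1$ put $\Lambda_N=\{2<Ng<3\}$, and define the probability measure
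$$\lambda_N=N\int_{2/N}^{3/N}\omega_t\,dt=\frac N{2\pi}|\nabla g|^2\,\mathbf 1_{\Lambda_N}\,dA.\tag{2.4}$$
Here $dA$ is area measure, and the second equality is the coarea formula.

By (2.1), $\int\log^+(r/|\zeta-z|)\,d\omega_t(\zeta)$ equals the mean of $g_t$ over $\partial D(z,r)$ minus $g_t(z)$. Therefore
$$\int\log^+\frac r{|\zeta-z|}\,d\lambda_N(\zeta)\le\max_{\overline D(z,r)}g\qquad(z\in\mathbb C,\ r>0).\tag{2.5}$$

## 3. The main estimate

**Proposition 1.** *Assume $P+B<\infty$. There are numbers $\varepsilon_N\le1+2(P+B)$, tending to $0$ as $N\to\infty$, with the following property. For any $N\ge1$ and any probability measure $\tau$ on $K$, put*
$$R(\zeta)=\frac1{N^5|\nabla g(\zeta)|^6}\int\frac{d\tau(z)}{|\zeta-z|^6}.$$
*Then, for every Borel set $\Sigma$,*
$$\int_\Sigma\log(1+R)\,d\lambda_N\le C\big(\lambda_N(\Sigma)^{1/2}+\varepsilon_N\big).$$

*Proof.* Write $\lambda=\lambda_N$ and $\Lambda=\Lambda_N$.

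**Step 1: a maximal function.** The function $u=\max(Ng,1)^{1/3}$ is Lipschitz on $\mathbb C$. By the coarea formula,
$$\int_{\mathbb C}|\nabla u|^2dA=2\pi\int_{1/N}^\infty\frac{N^2}9(Nt)^{-4/3}dt=\frac{2\pi N}3 .$$
Let $\mathcal M$ be the centered Hardy–Littlewood maximal function of $|\nabla u|$, taken over discs. It is positive and finite everywhere. Put $U=\mathcal M/(N|\nabla g|)$. By (2.4) and the maximal theorem,
$$\int U^2d\lambda\le\frac1{2\pi N}\int_{\mathbb C}\mathcal M^2dA\le C.\tag{3.1}$$

We claim that for all $\zeta\in\mathbb C$ and $r>0$ there is $s\in[r,2r]$ such that
$$|u(y)-u(\zeta)|\le9r\mathcal M(\zeta)\qquad\text{whenever }|y-\zeta|=s.\tag{3.2}$$
For any $s$, the mean of $u$ over $\partial D(\zeta,s)$ differs from $u(\zeta)$ by at most
$$\frac1{2\pi}\int_{D(\zeta,s)}\frac{|\nabla u(y)|}{|y-\zeta|}\,dA(y)\le s\mathcal M(\zeta).$$
Also $\int_{D(\zeta,2r)}|\nabla u|\,dA\le4\pi r^2\mathcal M(\zeta)$. So for a set of $s\in[r,2r]$ of positive measure, the arclength integral of $|\nabla u|$ over $\partial D(\zeta,s)$ is at most $4\pi r\mathcal M(\zeta)$. On almost every such circle the oscillation of $u$ is at most $2\pi r\mathcal M(\zeta)$. Since $2+2\pi<9$, (3.2) follows.

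By (3.2) and the maximum principle for the subharmonic function $g$,
$$\max_{\overline D(\zeta,r)}Ng\le\big(2+9r\mathcal M(\zeta)\big)^3\qquad(\zeta\in\Lambda,\ r>0).\tag{3.3}$$

**Step 2: the distance to $K$.** Choose a noncritical value $t_0\in[\frac1{2N},\frac1N]$. Let $Z$ consist of one point from each component of $E_{t_0}$, together with all $x\in X$ such that $g(x)>t_0$. Put $\varepsilon_N=\#Z/N$. Then
$$\varepsilon_N\le\frac1N+\sum_c\min\Big(2g(c),\frac1N\Big)+\sum_{x\in X}\min\Big(2g(x),\frac1N\Big).$$
Thus $\varepsilon_N\le1+2(P+B)$, and $\varepsilon_N\to0$ by dominated convergence. Define
$$Y(\zeta)=\sum_{a\in Z}\log^+\frac1{\mathcal M(\zeta)|\zeta-a|}.$$

Fix $a\in Z$. If its term is nonzero at $\zeta\in\Lambda$, then $\overline D(a,1/\mathcal M(\zeta))\subset\overline D(\zeta,2/\mathcal M(\zeta))$, and $Ng\le20^3$ on this disc by (3.3). Let $\rho$ be the supremum of $1/\mathcal M(\zeta)$ over all such $\zeta$, if there are any. Then $\rho<\infty$ and $Ng\le20^3$ on $\overline D(a,\rho)$. On $\Lambda$ the term is at most $\log^+(\rho/|\zeta-a|)$, so by (2.5) its $\lambda$-integral is at most $20^3/N$. Summing over $a$ gives
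$$\int Y\,d\lambda\le C\varepsilon_N.\tag{3.4}$$

Let $\zeta\in\Lambda\setminus K$ and $d=\operatorname{dist}(\zeta,K)$. We claim that
$$1/d\le36\,\mathcal M(\zeta)\,e^{Y(\zeta)}.\tag{3.5}$$
If some $a\in Z$ satisfies $|\zeta-a|\le2d$, then $\mathcal M(\zeta) e^{Y(\zeta)}\ge1/(2d)$ and we are done.

Otherwise, a point of $K$ nearest to $\zeta$ is not in $Z$, so it lies in $E_{t_0}$. Its component in $E_{t_0}$ contains a point of $Z$, and therefore meets every circle $\partial D(\zeta,s)$ with $d\le s\le2d$. On that component $u=1$, whereas $u(\zeta)>2^{1/3}>5/4$. Now (3.2) gives $1/4\le9d\mathcal M(\zeta)$, which proves (3.5).

**Step 3: a kernel with exactly known integral.** Put
$$k(z,\zeta)=\Big(1+N\lambda\big(\overline D(z,|\zeta-z|)\big)\Big)^{-2}.$$
The measure $\lambda$ gives no mass to circles. So for fixed $z$, the function $\zeta\mapsto\lambda(\overline D(z,|\zeta-z|))$ is uniformly distributed on $[0,1]$ under $\lambda$. Hence
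$$\int k(z,\zeta)\,d\lambda(\zeta)=\int_0^1\frac{ds}{(1+Ns)^2}=\frac1{N+1}.$$
The function $V(\zeta)=N\int k(z,\zeta)\,d\tau(z)$ therefore satisfies
$$\int V\,d\lambda\le1.\tag{3.6}$$

Let $\zeta\in\Lambda\setminus K$, $z\in K$ and $r=|\zeta-z|$. Apply (2.5) with radius $er$, and then (3.3):
$$1+N\lambda(\overline D(z,r))\le1+\max_{\overline D(\zeta,4r)}Ng\le C\big(1+r\mathcal M(\zeta)\big)^3 .$$
Squaring, dividing by $r^6$ and using (3.5), we get
$$r^{-6}\le C\big(r^{-1}+\mathcal M(\zeta)\big)^6k(z,\zeta)\le C\,\mathcal M(\zeta)^6e^{6Y(\zeta)}k(z,\zeta).$$
The set $\Lambda\cap K$ is finite. Integration against $\tau$ thus gives $R\le CU^6Ve^{6Y}$ $\lambda$-a.e., and so
$$\log(1+R)\le C+6U+V^{1/2}+6Y .$$
Integrate over $\Sigma$, and use the Cauchy–Schwarz inequality with (3.1), (3.4) and (3.6). ∎

## 4. Upper bounds

Assume $P+B<\infty$. Let $w$ be positive and continuous on $K$, and extend it to a positive continuous function on $\mathbb C$. For $n\ge1$ put $a_n=M_n(K,w)$. Then $a_n\ge\min_Kw>0$.

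By the Hahn–Banach and Riesz theorems, there is a complex measure $\sigma_n$ on $K$ such that
$$\int z^j\,d\sigma_n=0\quad(0\le j<n),\qquad\int z^n\,d\sigma_n=a_n,\qquad d|\sigma_n|=w\,d\tau_n,$$
where $\tau_n$ is a probability measure. For an integer $m\ge1$ define $F_{n,m}(\zeta)=\int(\zeta-z)^{-m}\,d\sigma_n(z)$. Near $\infty$,
$$F_{n,m}(\zeta)=\binom{n+m-1}{m-1}a_n\,\zeta^{-n-m}+\cdots.\tag{4.1}$$
Since $B<\infty$, the set $X$ has no limit point in $\Omega$. So $F_{n,m}$ is meromorphic in $\Omega$, with poles only in $X$, each of order at most $m$.

Take $m=6$. Average (2.2) and (2.3) over $2/n<t<3/n$, and use $\binom{n+5}5\ge n^5/120$. This gives
$$\log a_n\le C+6P-J_n+\int\log\frac{|F_{n,6}|}{n^5|\nabla g|^6}\,d\lambda_n,\tag{4.2}$$
where
$$J_n=n\int_{2/n}^{3/n}\sum_{y\in\Omega\cap\mathbb C}\operatorname{ord}_y(F_{n,6})\,g_t(y)\,dt\ \ge\ -6B .$$

**Proof of Theorem B(a).** Take $w=1$. The integrand in (4.2) is at most $\log R$, where $R$ is formed with $N=n$ and $\tau=\tau_n$. Proposition 1 gives
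$$\log M_n(K)\le C+6P+6B+C(1+\varepsilon_n)\le C(1+P+B).\qquad∎$$

To obtain the optimal exponent in the limit, we need a better bound for $J_n$.

**Lemma 2.** $\liminf_{n\to\infty}J_n\ge5P-B$.

*Proof.* Put $f_n=F_{n,1}$, so that $F_{n,6}=-f_n^{(5)}/120$. Let $T_n$ be the unweighted monic Chebyshev polynomial of $K$. The norms $\sup_K|T_n|$ are bounded, by Theorem B(a). Since $\sigma_n$ annihilates polynomials of degree less than $n$,
$$q_n(\zeta):=T_n(\zeta)f_n(\zeta)=\int\frac{T_n(z)}{\zeta-z}\,d\sigma_n(z).$$
Thus the $q_n$ are locally uniformly bounded in the domain $\Omega\setminus X$, and $q_n=a_n/\zeta+\cdots$ at $\infty$.

Let $\Phi=e^{g+i\tilde g}$, defined on the universal cover of $\Omega$. The functions $T_n\Phi^{-n}$ are uniformly bounded by the Bernstein–Walsh inequality, and they have modulus $1$ over $\infty$.

Take a subsequence along which $J_n$ tends to its lower limit. By Montel's theorem, we may assume that $q_n$ and $T_n\Phi^{-n}$ converge locally uniformly along it. Neither limit vanishes identically.

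Let $\mathcal Y$ be a finite set, each element of which is a critical point of $g$ or a point of $X$. For $y\in\mathcal Y$ put $k_y=\operatorname{ord}_y(\partial g)$. Choose small disjoint closed discs $D_y\subset\Omega\cap\mathbb C$ centered at these points. We require that $D_y$ contain no other critical point or point of $X$, and that neither limit function vanish on $\partial D_y$, for a fixed branch of $\Phi$ on $D_y$.

Near $\partial D_y$, the functions $G_n=f_n\Phi^n=q_n/(T_n\Phi^{-n})$ converge uniformly to a zero-free holomorphic function $G$. Apply Leibniz's rule to $f_n=G_n\Phi^{-n}$. It shows that
$$n^{-5}\Phi^nf_n^{(5)}\longrightarrow-G\,(\Phi'/\Phi)^5=-G\,(2\partial g)^5$$
uniformly on $\partial D_y$. By the argument principle, for large $n$,
$$\sum_{y'\in D_y}\operatorname{ord}_{y'}F_{n,6}=5k_y+\sum_{y'\in D_y}\operatorname{ord}_{y'}f_n\ge5k_y-\mathbf 1_X(y).$$
Since $F_{n,6}$ has at most six poles in $D_y$, counted with multiplicity,
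$$\sum_{y'\in D_y}\operatorname{ord}_{y'}(F_{n,6})\,g_t(y')\ge\big(5k_y-\mathbf 1_X(y)\big)\min_{D_y}g_t-6\operatorname*{osc}_{D_y}g .$$
The points outside the discs contribute at least $-6\sum_{x\in X\setminus\mathcal Y}g(x)$ to $J_n$. Let $n\to\infty$, then shrink the discs, and finally let $\mathcal Y$ exhaust the critical points and $X$. ∎

We next localize the weight. Fix $m\ge6$ and $\epsilon>0$. If $z\in K$ and $|\zeta-z|$ is small enough, then $w(z)\le e^\epsilon w(\zeta)$. So there is a constant $b$, independent of $n$, such that
$$|F_{n,m}(\zeta)|\le e^\epsilon w(\zeta)\Big(\int\frac{d\tau_n(z)}{|\zeta-z|^m}+b\Big)\qquad(\zeta\in E_3\setminus K).\tag{4.3}$$
The term $b$ is negligible. Indeed, $\log(1+x)\le\frac m2x^{2/m}$, so (2.4) gives, for every fixed $b'>0$,
$$\int\log\Big(1+\frac{b'}{N^{m-1}|\nabla g|^m}\Big)d\lambda_N\le\frac m{4\pi}\,b'^{\,2/m}N^{2/m-1}\operatorname{Area}(E_3)\xrightarrow[N\to\infty]{}0.\tag{4.4}$$

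**Proof of Theorem B(b).** First let $w$ be positive and continuous. Use (4.3) and (4.4) with $m=6$ and $\epsilon=1$. Together with Proposition 1 and the weak convergence $\lambda_n\to\mu_K$, they show that the integral in (4.2) is at most $C+\log S(w)+o(1)$. Lemma 2 then gives
$$\limsup_{n\to\infty}\log a_n\le C+\log S(w)+P+B .$$
A general upper semicontinuous $w\ge0$ is a decreasing limit of positive continuous weights $w_j$. We have $M_n(K,w)\le M_n(K,w_j)$ and $S(w_j)\to S(w)$, so the bound persists. ∎

**Proof of Theorem A(b).** We pass from weights to measures as in [3, §2]. For positive continuous $w$,
$$W_n(\mu)^2\le M_n(K,w)^2\int w^{-2}d\mu.\tag{4.5}$$
By Theorem B(b), it suffices to show that
$$\inf_wS(w)^2\int w^{-2}d\mu\le S(\mu).\tag{4.6}$$
By Lusin's theorem for $\mu+\mu_K$, the infimum does not change if we allow Borel weights bounded away from $0$ and $\infty$. Take $w^2=L$ on a $\mu_K$-null set carrying $\mu_s$, and $w^2=\min(\max(h,1/L),L)$ elsewhere. As $L\to\infty$, we have $S(w)^2\to S(\mu)$. By dominated convergence, $\int w^{-2}d\mu\to\mu_K(\{h>0\})\le1$. This proves (4.6). ∎

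## 5. Proof of Theorem C

The lower bounds follow from (1.1), applied to $\mu$ and to $w^2\mu_K$. By monotone approximation and (4.5)–(4.6), it suffices to prove $\limsup a_n\le S(w)$ for positive continuous $w$. We keep the notation of Section 4. Now $E=K$ and $P=B=0$.

**Reduction.** Fix an integer $m\ge8$ and $\epsilon,\delta\in(0,1)$. For large $n$ put $N=2n/m$ and
$$\lambda'=n\int_{m/n}^{(m+1)/n}\omega_t\,dt,\qquad R^*(\zeta)=\frac{(m-1)!\,e^{ng(\zeta)}}{n^{m-1}|\nabla g(\zeta)|^m}\int\frac{d\tau_n(z)}{|\zeta-z|^m}.$$
Then $\lambda'$ is a probability measure, and $\lambda'\le\frac m2\lambda_N$. By (2.2), (2.3) and (4.1),
$$\log a_n\le\int\log\frac{(m-1)!\,e^{ng}\,|F_{n,m}|}{n^{m-1}|\nabla g|^m}\,d\lambda'.$$
Use (4.3), (4.4) and the inequality $x+y\le(x+\epsilon)(1+y/\epsilon)$ for $x,y\ge0$. We obtain
$$\log a_n\le\log S(w)+\epsilon+\int\log(R^*+\epsilon)\,d\lambda'+o(1).\tag{5.1}$$

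**A good set of angles.** Let $\psi$ map $\{|\xi|>1\}$ conformally onto $\Omega$, with $\psi(\infty)=\infty$. It extends to a homeomorphism of the closures. We have $|\nabla g(\psi(\xi))|^{-1}=|\xi\psi'(\xi)|$, and $\omega_t$ is the image of $d\theta/2\pi$ under $\theta\mapsto\psi(e^{t+i\theta})$.

We use classical facts about Hardy spaces [13, Chapters 2–3]. Rectifiability gives $\psi'\in H^1$. At almost every $\xi_0\in\mathbb T$, the function $\psi'$ has a finite nonzero radial limit $\psi'(\xi_0)$, and this limit is also the derivative of $\psi$ along $\mathbb T$.

At such a point, $(\psi(\xi)-\psi(\xi_0))/(\xi-\xi_0)$ lies in $H^{1/2}$ and has continuous boundary values. By Smirnov's theorem it is the Poisson integral of those values. It therefore tends to $\psi'(\xi_0)$ as $\xi\to\xi_0$ in $\{|\xi|\ge1\}$, with no restriction on the approach.

By Egorov's theorem there is a closed set of angles $\Theta$, of normalized measure at least $1-\delta$, with the following properties. Both the radial limit of $\psi'$ and the limit of the difference quotient are uniform for $\xi_0=e^{i\theta}$, $\theta\in\Theta$. Moreover, $|\psi'(e^{i\theta})|$ is bounded away from $0$ and $\infty$ on $\Theta$. Put
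$$\Sigma=\{\psi(e^{t+i\theta}):t>0,\ \theta\notin\Theta\}.$$
Then $\lambda'(\Sigma)=\lambda_N(\Sigma)\le\delta$.

**The integral over $\Sigma$.** Koebe's theorem gives $\operatorname{dist}(\zeta,K)\ge(1-e^{-g(\zeta)})/(4|\nabla g(\zeta)|)$. For large $n$, this is at least $1/(n|\nabla g(\zeta)|)$ on $\operatorname{supp}\lambda'$. So $R^*\le C_mR$ there, where $R$ is formed with $N$ and $\tau_n$, and $C_m$ denotes constants depending only on $m$. Since $\log(1+C_mR)\le C_m\log(1+R)$ for $C_m\ge1$, Proposition 1 yields
$$\int_\Sigma\log(R^*+\epsilon)\,d\lambda'\le C_m\delta^{1/2}+o(1).\tag{5.2}$$

**The integral off $\Sigma$.** With $\xi=e^{t+i\theta}$, put
$$I_t(z)=t^{m-1}\int_\Theta\frac{|\xi\psi'(\xi)|^m}{|\psi(\xi)-z|^m}\,d\theta .$$
This function is subharmonic near $K$, so its maximum over $K$ is attained at a boundary point $z=\psi(e^{i\phi})$. Represent angles so that $|\theta-\phi|\le\pi$. Expanding both $\psi(\xi)$ and $\psi(e^{i\phi})$ at $e^{i\theta}$ gives
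$$\frac{|\xi\psi'(\xi)|}{|\psi(\xi)-\psi(e^{i\phi})|}=\frac{1+o(1)}{\sqrt{t^2+(\theta-\phi)^2}}\qquad\text{as }t+|\theta-\phi|\to0,$$
uniformly for $\theta\in\Theta$. For fixed $\eta>0$, the range $|\theta-\phi|\ge\eta$ contributes $O(t^{m-1})$ to $I_t$, because $\psi$ is a homeomorphism. Hence
$$\limsup_{t\to0}\max_KI_t\le\int_{\mathbb R}(1+x^2)^{-m/2}dx.$$
By Fubini's theorem, $\int_{\Sigma^c}R^*d\lambda'\le\kappa_m+o(1)$, where
$$\kappa_m=\max_{m\le s\le m+1}\frac{(m-1)!\,e^s}{2\pi s^{m-1}}\int_{\mathbb R}(1+x^2)^{-m/2}dx .$$
Since $\log x\le x-1$,
$$\int_{\Sigma^c}\log(R^*+\epsilon)\,d\lambda'\le\kappa_m-1+\epsilon+\delta+o(1).\tag{5.3}$$

Combine (5.1)–(5.3), let $n\to\infty$, and then let $\epsilon,\delta\to0$. We get
$$\limsup_{n\to\infty}\log a_n\le\log S(w)+\kappa_m-1.$$
By Stirling's formula, $(m-1)!\,e^s/s^{m-1}\sim\sqrt{2\pi m}$ uniformly for $m\le s\le m+1$. The integral in $\kappa_m$ is asymptotic to $\sqrt{2\pi/m}$. So $\kappa_m\to1$ as $m\to\infty$. ∎

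## 6. Lower bounds

We now prove Theorem A(a). Multiply $\mu$ by a constant so that $S(\mu)=1$. Let $\omega(z,\cdot)$ be harmonic measure for $\Omega$, so that $\omega(\infty,\cdot)=\mu_K$. The function $H(z)=\int\log h\,d\omega(z,\cdot)$ is harmonic in $\Omega$, and $H(\infty)=0$.

Let $Q$ be monic of degree $n$. The function $\log|Q|-ng$ is subharmonic and bounded above in $\Omega$, and its upper limits on $\partial\Omega$ are at most $\log|Q|$. So it is at most $\int\log|Q|\,d\omega(z,\cdot)$. Put $v=\log|Q|-ng+H/2$. Then $v(\infty)=0$, and Jensen's inequality gives
$$e^{2v(z)}\le\mathcal H(z):=\int|Q|^2h\,d\omega(z,\cdot)\qquad(z\in\Omega).\tag{6.1}$$
The function $\mathcal H$ is harmonic in $\Omega$, with $\mathcal H(\infty)=\int|Q|^2h\,d\mu_K$.

### 6.1. The case $g\equiv0$ on $E$

For a measure $\nu$, let $\mathcal D_N(\nu)=\det\big(\int z^j\bar z^k\,d\nu\big)_{0\le j,k<N}$. This determinant is the product of the minimal squared $L^2(\nu)$ norms of monic polynomials of degrees $0,\dots,N-1$.

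Fix a noncritical $t>0$ and put $\mu'=e^H\omega_t+\mu|_X$. Integrating (6.1) against $\omega_t$ shows that $\int|Q|^2d\mu'\le e^{2nt}\int|Q|^2d\mu$. Hence
$$\sum_{n<N}\log W_n(\mu)^2\ge\log\mathcal D_N(\mu')-N(N-1)t.\tag{6.2}$$

Let $\Gamma_1,\dots,\Gamma_l$ be the curves that form $\partial E_t$. Put $\alpha_j=\omega_t(\Gamma_j)$ and $\nu_j=\omega_t|_{\Gamma_j}/\alpha_j$. Choose a smooth parametrization $\gamma_j:\mathbb R/\mathbb Z\to\Gamma_j$ that carries Lebesgue measure to $\nu_j$. Thus $|\gamma_j'|=2\pi\alpha_j/|\nabla g\circ\gamma_j|$.

Fix distinct points $x_1,\dots,x_k\in X$ with $g(x_i)>t$, where $k=0$ is allowed. Choose disjoint closed discs $D_i\subset\{g>t\}$ centered at them. We have $\mu(D_i)>0$, because $\operatorname{supp}\mu=K$. For large $N$, choose integers $N_j=\alpha_jN+O(1)$ with $\sum N_j=N-k$. All $O(1)$ terms below are bounded independently of $N$.

Take independent random variables $\theta_j$, uniform on $\mathbb R/\mathbb Z$, and $y_i$, with law $\mu|_{D_i}/\mu(D_i)$. Put $z_{ja}=\gamma_j(\theta_j+a/N_j)$, and form the random measure
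$$\Xi=\sum_{j=1}^l\frac{\alpha_j}{N_j}\sum_{a=1}^{N_j}e^{H(z_{ja})}\delta_{z_{ja}}+\sum_{i=1}^k\mu(D_i)\,\delta_{y_i}.$$
Then $\mathbb E\,\Xi\le\mu'$. Since $\log\det$ is increasing and concave on positive definite matrices,
$$\log\mathcal D_N(\mu')\ge\mathbb E\log\mathcal D_N(\Xi).\tag{6.3}$$
The measure $\Xi$ has exactly $N$ atoms. By Vandermonde's formula, $\mathcal D_N(\Xi)$ is the product of their masses times the product of $|z-z'|$ over ordered pairs of distinct atoms.

To evaluate the pairs lying on one curve, put
$$\phi_j(s)=\int_0^1\log\frac{|\gamma_j(\theta+s)-\gamma_j(\theta)|}{|e^{2\pi is}-1|}\,d\theta,\qquad I(\nu,\nu')=\iint\log|z-z'|\,d\nu(z)\,d\nu'(z').$$
The function $\phi_j$ is smooth and periodic, and
$$\int_0^1\phi_j(s)\,ds=I(\nu_j,\nu_j),\qquad\phi_j(0)=\log\alpha_j-\int\log|\nabla g|\,d\nu_j.$$
The trapezoidal rule gives $\sum_{a=0}^{N_j-1}\phi_j(a/N_j)=N_jI(\nu_j,\nu_j)+O(1/N)$. Also $\prod_{a=1}^{N_j-1}|e^{2\pi ia/N_j}-1|=N_j$. Therefore
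$$\mathbb E\sum_{a\ne b}\log|z_{ja}-z_{jb}|=N_j^2I(\nu_j,\nu_j)+N_j\log\frac{N_j}{\alpha_j}+N_j\int\log|\nabla g|\,d\nu_j+O(1).$$
The second term cancels the factors $\alpha_j/N_j$ in the masses. Put $\nu=\sum N_j\nu_j$. Using independence for the remaining pairs, we get
$$\mathbb E\log\mathcal D_N(\Xi)=I(\nu,\nu)+\int(H+\log|\nabla g|)\,d\nu+2\sum_i\mathbb E\int\log|y_i-z|\,d\nu(z)+O(1).$$

Now $\nu=(N-k)\omega_t+\eta$, where $\eta$ has total mass zero and is a linear combination of the $\nu_j$ with bounded coefficients. By (2.1), $I(\omega_t,\eta)=0$, and so $I(\nu,\nu)=(N-k)^2t+O(1)$. Using (2.1), (2.3) and $\int H\,d\omega_t=0$, we obtain
$$\mathbb E\log\mathcal D_N(\Xi)=N(N-1)t+N\Big(\sum_cg_t(c)+2\sum_i\mathbb E\,g_t(y_i)\Big)+O(1).$$
Insert this in (6.2) and (6.3), let $N\to\infty$, and then shrink the discs $D_i$. The result is
$$\liminf_{N\to\infty}\frac1N\sum_{n<N}\log W_n(\mu)^2\ge\sum_cg_t(c)+2\sum_{i=1}^kg_t(x_i).$$
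Let $t\to0$ and take the supremum over finite subsets of $X$. The right side becomes $P+2B$, as required.

### 6.2. The case $g\not\equiv0$ on $E$

Here $P=\infty$, and we must show that $\frac1N\sum_{n<N}\log W_n(\mu)\to\infty$.

**Annuli around an irregular point.** By the maximum principle, $g(x)>0$ for some $x\in\operatorname{supp}\mu_K$. Put $t=g(x)/3$. The open set $\{g<2t\}$ is thin at $x$. So is $E\cap\{g>0\}$, which is a polar $F_\sigma$ set by Frostman's theorem.

If an $F_\sigma$ set is thin at $x$, then the radii $r<1$ for which it meets $\partial D(x,r)$ form a set of finite logarithmic measure [15, §5.4]. Hence there are arbitrarily small circles about $x$ that lie in $\Omega\cap\{g\ge2t\}$.

Fix $k\ge1$. The point $x$ belongs to $\operatorname{supp}\mu_K$ and is not an atom. So we can choose disjoint closed annuli $A_1,\dots,A_k$, bounded by such circles, with $0<\alpha_j:=\mu_K(A_j)<1$. Let $L\subset\Omega\cap\mathbb C\cap\{g>t\}$ be a compact neighborhood of their boundary circles. Choose $\chi_j\in C_c^\infty(\mathbb C)$ with disjoint supports, such that $0\le\chi_j\le1$ and $\chi_j=\mathbf 1_{A_j}$ off $L$.

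**A flux inequality.** We claim that every nonnegative superharmonic function $s$ on $\Omega$ satisfies
$$\sum_{j=1}^k\Big|\frac1{2\pi}\int s\,\Delta\chi_j\,dA\Big|\le\frac2t\,s(\infty).\tag{6.4}$$
Let $\chi=\sum\pm\chi_j$ with arbitrary signs. Let $G_\Omega(y,z)$ be the Green function of $\Omega$, and put
$$p(y)=\frac1{2\pi}\int G_\Omega(y,z)\,\Delta\chi(z)\,dA(z).$$
The function $p$ is bounded and tends to $0$ quasi-everywhere on $\partial\Omega$, and $p+\chi$ is harmonic in $\Omega$. The extended maximum principle gives $|p+\chi|\le1$, so $|p|\le2$. In particular, $|p|\le2g/t$ on $L$. Since $p$ is harmonic off $L$, the same principle gives $|p|\le2g/t$ throughout $\Omega$.

If $s$ is the Green potential of a measure $\rho$, then Fubini's theorem gives
$$\Big|\frac1{2\pi}\int s\,\Delta\chi\,dA\Big|=\Big|\int p\,d\rho\Big|\le\frac2t\int g\,d\rho=\frac2t\,s(\infty).$$
A general $s$ is the increasing limit of the Green potentials $\min(s,ig)$, $i=1,2,\dots$, so the same bound holds for it. A suitable choice of signs yields (6.4).

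**Counting zeros.** Let $Q=\prod_{i=1}^n(z-z_i)$ be the extremal polynomial for $W_n(\mu)$, and put $\ell_n=\frac12\log(1+W_n(\mu)^2)$. By (6.1), the functions $s_1=\frac12\log(1+\mathcal H)$ and $s_2=s_1-v$ are nonnegative and superharmonic in $\Omega$. They satisfy $s_1(\infty)=s_2(\infty)\le\ell_n$ and $v=s_1-s_2$. Moreover,
$$\frac1{2\pi}\int v\,\Delta\chi_j\,dA=\sum_i\chi_j(z_i)-n\alpha_j+\beta_j,$$
where $\beta_j=\frac1{4\pi}\int H\,\Delta\chi_j\,dA$ does not depend on $n$.

The number $\chi_j(z_i)$ is an integer unless $z_i\in L$. The zeros in $L$ are few, since by Jensen's inequality and $S(\mu)=1$,
$$t\,\#\{i:z_i\in L\}\le\sum_ig(z_i)=\int\log|Q|\,d\mu_K\le\log W_n(\mu)\le\ell_n .$$
Applying (6.4) to $s_1$ and $s_2$, we conclude that
$$\sum_{j=1}^k\operatorname{dist}(n\alpha_j-\beta_j,\mathbb Z)\le\frac{5\ell_n}t .$$

We have $\operatorname{dist}(y,\mathbb Z)\ge(1-\cos2\pi y)/(2\pi)$ for real $y$. Since $\alpha_j\notin\mathbb Z$, the Cesàro means of $\cos2\pi(n\alpha_j-\beta_j)$ tend to $0$. Hence
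$$\liminf_{N\to\infty}\frac1N\sum_{n<N}\ell_n\ge\frac{kt}{10\pi}.$$
By (1.1), $W_n(\mu)\ge1$, so $\ell_n\le\log W_n(\mu)+\frac12\log2$. Since $k$ is arbitrary, this completes the proof of Theorem A(a). ∎

**Proof of Theorem B(c).** Let $\rho$ be a probability measure with support $K$, and put $\mu=(1-\epsilon)\mu_K+\epsilon\rho$ with $0<\epsilon<1$. Then $M_n(K)\ge W_n(\mu)$ and $S(\mu)\ge1-\epsilon$. Theorem A(a) gives $\limsup M_n(K)^2\ge(1-\epsilon)e^{P+2B}$. Let $\epsilon\to0$. ∎
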